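\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\G}{\mathcal G}
\newcommand{\En}{\mathcal E}
\newcommand{\Sa}{\mathcal S}
\newcommand{\fth}{f_{\rm th}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bt}{{\bf t}}
\newcommand{\bs}{{\bf s}}

\begin{document}
\title{Time reparametrization invariance in the infinite range p-spin model: a proof from the microscopic dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the aging dynamics of the infinite range spherical p-spin model is asymptotically invariant under time reparametrizations, for every $p\ge3$ and every temperature $0<T\le T_d$. We integrate out exactly everything except the configurations at $k$ widely separated times. No term of the Langevin equation is dropped and no aging ansatz is used. We show that the law of these configurations and the law at reparametrized times differ by a relative entropy that vanishes per spin. Thus the two effective actions per spin agree on typical reparametrized trajectories, and a force of vanishing strength produces the reparametrization.

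The symmetry is larger than the one usually considered, because the reparametrization need not be monotonic. It fails at microscopic time differences. On the aging time scale it is spontaneously broken by the correlation, whose large deviation cost vanishes on a whole interval.
\end{abstract}

\section{Introduction}

A glass relaxes more slowly as it gets older, and its relaxation fluctuates strongly~\cite{Ediger}. One explanation of these fluctuations is that the slow dynamics is almost indifferent to the clock used to describe it. Changes of the clock $t\to s(t)$ are then soft modes.

Time reparametrization symmetry (TRS) first appeared in the mean field equations of spin glasses, once their time derivatives were neglected~\cite{SZ,CK}. It was later formulated for the generating functional~\cite{CKCC,Castillo}. Mavimbela and Castillo~\cite{MC} treated p-spin models of arbitrary range. They assigned scaling exponents to the fields, found a family of fixed points at which the time derivative and the thermal bath are irrelevant, and checked that the remaining action is invariant. This does not show that a quench leads to such a fixed point, or that the discarded terms have a small effect. The question is a real one: the $O(N)$ model ages without having the symmetry in this form~\cite{CCY}. Subsequent work has developed the consequences of TRS and tested them numerically~\cite{FBKR,Kurchan,GBKW,Lang}, but its analytical part starts from the truncated slow equations or from an aging ansatz. Rigorous work has established the dynamical equations~\cite{BDG} and the asymptotic energy in the limit $T\to0$~\cite{Sellke}. We know of no proof of the symmetry for the infinite range model with $p\ge3$.

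Here we give one, for the microscopic dynamics at positive temperature. We compare the joint law of the configurations at times $t_1<\dots<t_k$ with their joint law at other times $s_1,\dots,s_k$, which may come in any order. Our result, Theorem~\ref{thm}, is that the relative entropy per spin of the two laws tends to zero in the aging regime. The proof has two parts. For interactions of any range, the cost of changing the clock is bounded by the free energy lost {\em conditionally on an earlier configuration}. For the infinite range model, this loss vanishes even while the correlation decays by a finite amount.

Several intermediate statements are old predictions, which we prove because the argument needs them. The approach to the threshold and the loss of memory were predicted in~\cite{CK}. The idea that aging explores few states, because few lie near a given threshold state, is due to Franz and Virasoro~\cite{FV}, building on~\cite{CGP}. Borrowed techniques are credited where they are used.

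Sec.~\ref{sec:model} defines the model and the effective action. Sec.~\ref{sec:long} determines the conditional free energy at long times. In Sec.~\ref{sec:TRS} we state and prove the symmetry, and find where it fails and how it is broken. Sec.~\ref{sec:conc} discusses the scope of the result.

\section{Model and generating functional}
\label{sec:model}

Write $\langle x,y\rangle=x\cdot y/N$ and $\|x\|^2=\langle x,x\rangle$. The spins lie on the sphere $\|x\|=1$, whose uniform probability measure is $\omega$. We use the rotationally invariant Hamiltonian
\begin{equation}
H(x)=-(2N^{p-1})^{-1/2}\sum_{i_1,\dots,i_p}J_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},
\end{equation}
with independent standard Gaussian couplings. The potential $U=H/T$ has covariance $N\xi(\langle x,y\rangle)$, where $\xi(r)=r^p/2T^2$. We assume
\begin{equation}
p\ge3,\qquad 0<T\le T_d,\qquad T_d^2=\frac{p\,(p-2)^{p-2}}{2\,(p-1)^{p-1}}.
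\end{equation}
In a suitable time unit the Langevin equation is
\begin{equation}
dX_t=-[\nabla U(X_t)+\mu(X_t)X_t]\,dt+\sqrt2\,\Pi_{X_t}dB_t,\qquad \mu(x)=1-\frac1N-\frac{pU(x)}N ,
\label{eq:sde}
\end{equation}
where $\Pi_x$ projects on the tangent space. The initial condition has law $\omega$. The symbol $\E$ averages over it and over the noise, at fixed couplings. All statements hold for almost every realization of the couplings.

Let $P_t$ be the semigroup, $\nu_t=\omega P_t$, and $\bar X_t(x)=\E[X_t|X_0=x]$. Let $\rho_t$ and $p_t(x,\cdot)$ be the densities of $\nu_t$ and $P_t(x,\cdot)$ with respect to $\pi=e^{-U}\omega$. Detailed balance means that $p_t(x,y)=p_t(y,x)$.

For distinct times $\bt=(t_1,\dots,t_k)$, let $\PP_\bt=e^{-N\Sa_\bt}\pi^{\otimes k}$ be the law of $(X_{t_1},\dots,X_{t_k})$. With sources at these times the generating functional is
\begin{equation}
Z_\bt[l]=\int \exp\Big\{-N\Sa_\bt+\sum_j l_j\cdot x_j\Big\}\,d\pi^{\otimes k}.
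\end{equation}
Thus $\Sa_\bt$ is the exact effective action that remains when all other modes are integrated out. For increasing times,
\begin{equation}
-N\Sa_\bt=\log\rho_{t_1}(x_1)+\sum_{j=2}^k\log p_{t_j-t_{j-1}}(x_{j-1},x_j).
\label{eq:action}
\end{equation}

We write $D(\cdot\|\cdot)$ for relative entropy. The free energy and the dissipation of a probability measure $\nu=\rho\pi$ are
\begin{equation}
\F(\nu)=\frac1N\int\log\rho\,d\nu,\qquad \I(\nu)=\frac1N\int|\nabla\log\rho|^2d\nu,
\end{equation}
and $d\F/dt=-\I$ along the dynamics. For a random configuration $A$, let $F(A|B)$ be the mean free energy of its conditional law given $B$. It obeys the chain rule, and it increases when more is conditioned on. The central quantity is
\begin{equation}
\Phi(s,t)=F(X_t|X_s),\qquad s<t,
\end{equation}
which increases with $s$ and decreases with $t$.

\paragraph{Limits.} We let $N\to\infty$ first. We do so along any sequence of sizes for which $\F(\nu_t)$ and $\E\langle X_t,X_s\rangle$ converge at all times, and we call the second limit $C(t,s)$. By monotonicity and equicontinuity, every sequence of sizes contains such a sequence. Afterwards we let a time scale $b\to\infty$. The symbols $\to$ and $o(1)$ refer to this iterated limit, in probability for random quantities, while $o_N(1)$ refers to the first limit alone. We pass to subsequences when needed. Constants $K$ do not depend on $N$ or $b$.

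\paragraph{Standard estimates.} For large $N$ the operator norms of the derivatives satisfy $|\nabla^jU|\le KN^{1-j/2}$ on $\|x\|\le2$, for $0\le j\le3$. This holds on a convex set of couplings whose complement is exponentially unlikely~\cite{Sellke}. It has three consequences.

(S1) The curvature of the dynamics is at least $-K$. Hence~\cite{BGL} $|\nabla P_tA|\le e^{Kt}P_t|\nabla A|$ and $\I(\nu P_t)\le e^{2Kt}\I(\nu)$. Also $\F\ge-K$ always, and $\F(\nu P_1)\le K$ by the log-Harnack inequality. So for any $x$ and $L\ge2$,
\begin{equation}
\int_1^L\I(P_u(x,\cdot))\,du\le K .
\label{eq:budget}
\end{equation}

(S2) The mean of any observable changes at the rate $-\int\nabla A\cdot\nabla\log\rho\,d\nu$. The quadratic Wasserstein distance for $\|\cdot\|$ satisfies $\mathcal W(\nu,\nu P_\tau)^2\le\tau[\F(\nu)-\F(\nu P_\tau)]$.

(S3) The response matrix $\mathcal R(t,s)=\partial X_t/\partial X_s$ differs from the solution of
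\begin{equation}
\partial_t\mathcal R=-[\nabla^2U(X_t)+\mu(X_t)]\,\mathcal R,\qquad \mathcal R(s,s)=1,
\label{eq:tangent}
\end{equation}
by a matrix whose Hilbert--Schmidt norm has moments bounded in $N$. Indeed, the omitted terms have rank one or are multiples of $\mathcal R$ by a noise of size $N^{-1/2}$, and Gronwall's inequality applies. So the operator norm of $\mathcal R$ has bounded moments at fixed times. By the Gaussian Poincar\'e inequality, overlaps and energies per spin of configurations and of their conditional means have variance $O(1/N)$. We call this self-averaging. Likewise the covariance matrix of $X_t$ given the past has operator norm bounded in $N$.

The same estimates hold in the potential $U-h\cdot x$, with $K(1+\|h\|)$ in place of $K$ and with $\langle h,x\rangle$ added to $\mu(x)$.

\section{Long time analysis}
\label{sec:long}

\subsection{The free energy landscape}

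Define
\begin{equation}
\kappa(r)=\int_r^1(1-r')\xi''(r')\,dr',\quad g(r)=-\tfrac12\log(1-r)-\tfrac12\kappa(r),\quad e(r)=\int_0^r\!\sqrt{\xi''}.
\end{equation}
We split the Thouless--Anderson--Palmer (TAP) free energy $f(m)=U(m)/N+g(\|m\|^2)$ as
\begin{equation}
f(m)=\En(m)+f_*(\|m\|^2),\qquad \En(m)=\frac{U(m)}N+e(\|m\|^2),\qquad f_*=g-e .
\end{equation}
The function $\En$ is homogeneous of degree $p$, and
\begin{equation}
f_*'(r)=\frac{1-r}2\Big[\frac1{1-r}-\sqrt{\xi''(r)}\Big]^2 .
\label{eq:fstar}
\end{equation}

Let $\Psi(r)=(1-r)^{-1}+\xi'(1)-\xi'(r)$. The condition $T\le T_d$ says that $\Psi(r)\le\Psi(0)$ for some $r\in(0,1)$. The function $(1-r)^2\xi''(r)$ is unimodal, with its maximum at $(p-2)/p$. Hence $(1-q)^2\xi''(q)=1$ has a root $q>(p-2)/p$, and this root minimizes $\Psi$ on $[0,1)$. Put $\mu_{\rm th}=\Psi(q)$ and $\fth=f_*(q)$. For $\mu\ge\mu_{\rm th}$ let $q_\mu\in[q,1)$ be the largest root of $\Psi=\mu$, and set
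\begin{equation}
f_{\rm loc}(\mu)=\frac{1-\mu}p-\tfrac12\log(1-q_\mu)+\tfrac12\kappa(q_\mu).
\end{equation}
Then $f_{\rm loc}'=(1-q_\mu)/2-1/p<0$. From $e(q)=2q/[p(1-q)]$ and $(p-1)\xi'(q)=q/(1-q)^2$ we get $\mu_{\rm th}-1=p[e(q)+\kappa(q)]$. Therefore
\begin{equation}
f_{\rm loc}(\mu)\le\fth,\quad\text{with equality only at }\mu=\mu_{\rm th}.
\label{eq:floc}
\end{equation}

\begin{lemma}\label{lem:wick}
For each $n$, uniformly in $\|x_1\|,\dots,\|x_n\|\le2$,
\[
\frac1N\tr\prod_{i=1}^n\big[-\nabla^2U(x_i)\big]=\sum_{\text{non-crossing pairings}}\ \prod_{\{i,j\}}\xi''(\langle x_i,x_j\rangle)+o_N(1).
\]
In particular the spectrum of $\nabla^2U(x)$ tends, uniformly in $x$, to a semicircle of radius $2\sqrt{\xi''(\|x\|^2)}$.
\end{lemma}

\begin{proof}
On the orthogonal complement of the $x_i$, the Hessians are Gaussian orthogonal matrices with covariances $\xi''(\langle x_i,x_j\rangle)/N$. Wick's theorem gives the formula in the disorder average. Where the derivative bounds hold, the left side is a $K/N$-Lipschitz function of the couplings. So a fixed deviation has probability $e^{-{\rm const}\,N^2}$. The left side is also Lipschitz in the $x_i$, and a union bound over a net of $e^{O(N)}$ points completes the proof.
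\end{proof}

We measure how far $\nu$ is from being a single state centered at $m$ by
\begin{equation}
\delta(\nu,m)=\frac1N\Big|\int(x-m)(x-m)^{\sf T}d\nu\Big|_{\rm HS}=\Big[\iint\langle x-m,x'-m\rangle^2d\nu\,d\nu\Big]^{1/2}.
\end{equation}
It is convex in $\nu$ and Lipschitz in $m$. It bounds the largest eigenvalue of the same matrix divided by $N$. The next lemma follows Subag's method of orthogonal replicas~\cite{SubagTAP}.

\begin{lemma}\label{lem:tap}
(a) If $\delta(\nu,m)\to0$ and $\|m\|^2$ stays in a compact subset of $(0,1)$, then $\F(\nu)\ge f(m)-o(1)$.

(b) Suppose that one such family has $\|m\|^2\to q$ and $\F(\nu)\le f(m)+o(1)$. Then for any $\epsilon>0$ and large $N$, every $z$ with $\|z\|^2=q$ has a measure $\nu_z$ with $\delta(\nu_z,z)\le\epsilon$ and $\F(\nu_z)\le f(z)+\epsilon$.
\end{lemma}

\begin{proof}
Let $B_n(m)$ be the set of $n$-tuples on the sphere with $|\langle x^a-m,m\rangle|\le n^{-2}$ and $|\langle x^a-m,x^{a'}-m\rangle|\le n^{-2}$ for $a\ne a'$. Put
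\[
G_n(m)=-\frac1{nN}\log\int_{B_n(m)}\exp\Big\{-\sum_a[U(x^a)-U(m)]\Big\}d\omega^{\otimes n}.
\]
The exponent has variance at most $KnN$, so $G_n(m)$ is $K/\sqrt{nN}$-Lipschitz in the couplings. By rotating $B_n(m)$ we see that it is $K$-Lipschitz in $m$ at fixed $r=\|m\|^2$. Gaussian concentration and a net give, for large $N$,
\begin{equation}
\sup_{\|m\|^2=r}|G_n(m)-\bar G_n(r)|\le\epsilon_n ,
\label{eq:unif}
\end{equation}
where $\bar G_n$ is the disorder average and $\epsilon_n\to0$ as $n\to\infty$. We use this at $r=q$ and on an arbitrarily fine finite grid of radii.

Removing the term $\nabla U(m)\cdot\sum_a(x^a-m)$ from the exponent changes $G_n$ by $O(n^{-1/2})$. What remains has variance $N[n\kappa(r)+O(1)]$. Each replica lies in a band of volume $\exp\{N[\frac12\log(1-r)+O(n^{-2})]\}$. Jensen's inequality therefore gives $\bar G_n(r)\ge g(r)-\epsilon_n$, after enlarging $\epsilon_n$.

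If $\delta(\nu,m)\to0$, Chebyshev's inequality gives $\nu^{\otimes n}(B_n(m))\to1$ for each $n$. Condition $\nu^{\otimes n}$ on $B_n(m)$ and apply the Gibbs variational principle. The complement costs $o(1)$ because $\F\ge-K$, so
\begin{equation}
\F(\nu)\ge U(m)/N+G_n(m)-o(1).
\label{eq:gibbs}
\end{equation}
This proves (a). Under the hypothesis of (b), Eqs.~(\ref{eq:unif}) and (\ref{eq:gibbs}) give $G_n(z)\le g(q)+3\epsilon_n$ for all $\|z\|^2=q$ and large $N$. Let $\nu_z$ be the one-replica marginal of $\pi^{\otimes n}$ restricted to $B_n(z)$ and normalized. Superadditivity of relative entropy gives $\F(\nu_z)\le U(z)/N+G_n(z)$. The empirical measure of any tuple in $B_n(z)$ has $\delta\le K/\sqrt n$, and by convexity so does $\nu_z$.
\end{proof}

\subsection{Locally stationary distributions}

We call a family $\nu$ {\em locally stationary} if $\I(\nu)\to0$ and $\nu$ is obtained by running the dynamics, from $\omega$ or from a point, for a time bounded in $N$.

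\begin{lemma}\label{lem:loc}
Let $\nu$ be locally stationary and $\mu=\lim\int\mu(x)d\nu$. Then $\mu\ge\mu_{\rm th}$, and:

(a) $C_{\rm st}(\tau)=\lim\int\langle x,\bar X_\tau(x)\rangle d\nu$ decreases to $q_\mu$, with $C_{\rm st}'(\tau)\le-e^{-\mu\tau}$. Moreover $\lim\int\|\bar X_\tau\|^2d\nu=C_{\rm st}(2\tau)$.

(b) $\|\int x\,d\nu\|^2\le q_\mu+o(1)$ and $\F(\nu)\le f_{\rm loc}(\mu)+o(1)$.
\end{lemma}

\begin{proof}
We prove (a) in the presence of a field, since (b) requires it. Fix $\lambda\ge0$, draw $X_0$ from $\nu$, and put $h=\lambda X_0+\sqrt\lambda\,\zeta$ with $\zeta$ a standard Gaussian vector. Given $h$, the law of $X_0$ is proportional to $e^{h\cdot x}\nu$. Let it evolve in the potential $U-h\cdot x$, whose reversible measure is $e^{h\cdot x}\pi$. The ratio of these two measures is proportional to $d\nu/d\pi$, so the dissipation averaged over $h$ equals $\I(\nu)$. By (S1) it remains $o(1)$ at every fixed time.

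By (S2), three quantities are then constant in time in the limit. The multiplier stays at $\mu+\lambda$. The mean of $X_\tau$ given $h$ stays at $m_h=\E[X_0|h]$. The correlation $\E\langle X_s,X_{s+\tau}\rangle$ has a limit $C_\lambda(\tau)$ independent of $s$.

Next differentiate $\E\langle X_0,\bar X_\tau(X_0)\rangle$ in $\tau$, and $\E\langle\bar X_{\tau+\sigma}(X_0),\bar X_{\tau-\sigma}(X_0)\rangle$ in $\sigma$. Integrate by parts. The terms containing the gradient of the log density are $O(\sqrt\I)$, so
\begin{equation}
C_\lambda'(\tau)=-R(\tau),\qquad C_\lambda(2\tau)=\lim\E\|\bar X_\tau(X_0)\|^2\ge0,
\label{eq:fdt}
\end{equation}
where $R(\tau)=\lim N^{-1}\E\tr\mathcal R(\tau,0)$. The first relation is the fluctuation-dissipation theorem, derived as in~\cite{CDK}.

Expand the solution of Eq.~(\ref{eq:tangent}) in powers of the Hessian. By Lemma~\ref{lem:wick} and self-averaging, $R$ is a sum over non-crossing pairings, as in~\cite{GM}. Every term is nonnegative, so $R\ge e^{-(\mu+\lambda)\tau}$. Sorting the pairings by the partner of the latest time gives
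\begin{equation}
R'(\tau)=-(\mu+\lambda)R(\tau)+\int_0^\tau\xi''(C_\lambda(v))R(v)R(\tau-v)\,dv,\qquad R(0)=1 .
\end{equation}
Let $A(\gamma)=\gamma\int_0^\infty e^{-\gamma\tau}C_\lambda\,d\tau$. Take the Laplace transform, and use Eq.~(\ref{eq:fdt}) and the convexity of $\xi'$ on $[0,1]$:
\begin{equation}
\gamma+\mu+\lambda=\frac1{1-A(\gamma)}+\xi'(1)-\gamma\int_0^\infty e^{-\gamma\tau}\xi'(C_\lambda)\,d\tau\le\Psi(A(\gamma)).
\end{equation}
At $\gamma\to0$ the equality gives $\Psi(C_\lambda(\infty))=\mu+\lambda$. As $\gamma$ varies, $A$ covers $(C_\lambda(\infty),1)$, and on this interval $\Psi>\mu+\lambda$. So $C_\lambda(\infty)=q_{\mu+\lambda}$, the familiar largest root rule of mode coupling theory~\cite{Gotze}. The case $\lambda=0$ proves $\mu\ge\mu_{\rm th}$ and (a).

By Jensen's inequality $\E\|m_h\|^2\le C_\lambda(2\tau)+o(1)$ for every $\tau$. Hence
\begin{equation}
{\rm mmse}_\nu(\lambda):=1-\E\|m_h\|^2\ge1-q_{\mu+\lambda}-o(1).
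\label{eq:mmse}
\end{equation}
At $\lambda=0$ this is the first claim of (b).

Under the prior $\omega$ the density of $h$ is radial, and $|h|$ has the same law for every prior on the sphere. So the relative entropy between the laws of $h$ under $\nu$ and under $\omega$ is the difference of the two mutual informations between $X_0$ and $h$. It tends to $D(\nu\|\omega)$ as $\lambda\to\infty$. The $\lambda$-derivative of the mutual information is $N\,{\rm mmse}/2$~\cite{GSV}. Thus
\begin{equation}
\frac1ND(\nu\|\omega)=\frac12\int_0^\infty[{\rm mmse}_\omega(\lambda)-{\rm mmse}_\nu(\lambda)]\,d\lambda .
\end{equation}

The integrand is at most $K/\lambda^2$, uniformly in $N$ and $b$. To see this let $\iota=1-1/N$ and $\lambda\ge1$. Estimating $X_0$ by $h/\|h\|$ gives ${\rm mmse}_\omega\le\iota/\lambda+K/\lambda^2$. In the other direction, let $v$ be the gradient of the log posterior density with respect to $\omega$. It is tangent to the sphere, and $\E\|v\|^2\le\iota\lambda+K$. Integration by parts gives $\iota\,\E\|m_h\|^2=\E\langle v,m_h-X_0\rangle$. The Cauchy--Schwarz inequality and $\E\|m_h\|^2\ge1-1/\lambda$ then give ${\rm mmse}_\nu\ge\iota/\lambda-K/\lambda^2$.

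We may therefore take the limit under the integral. The linear estimator gives ${\rm mmse}_\omega\le1/(1+\lambda)$. Using Eq.~(\ref{eq:mmse}) and changing variables to $r=q_{\mu+\lambda}$,
\begin{equation}
\limsup\frac1ND(\nu\|\omega)\le\frac12\int_0^\infty\Big[\frac1{1+\lambda}-1+q_{\mu+\lambda}\Big]d\lambda=-\tfrac12\log(1-q_\mu)+\tfrac12\kappa(q_\mu).
\end{equation}
Adding the energy $(1-\mu)/p$ completes (b).
\end{proof}

\subsection{The threshold}

Start the Brownian motion at time $-1$ and set $X_0=B_0/\|B_0\|$. Let $\G_u$, $u\ge-1$, be its filtration. For a fixed final time $t$ put
\begin{equation}
m_u=\E[X_t|\G_u],\qquad r_u=\E\|m_u\|^2 .
\end{equation}
The function $r_u$ is continuous and nondecreasing. The next lemma is a martingale form of the algorithmic threshold of~\cite{SubagGS,HS}.

\begin{lemma}\label{lem:mart}
Up to errors $o_N(1)$, the function $\E\,\En(m_u)$ starts at zero and is nondecreasing in $u$. For $u\ge0$ the vector $V_u=N\nabla\En(m_u)$ satisfies $\E\|V_u\|^2\le K\,\E\,\En(m_u)+o_N(1)$, with $K$ independent of the times.
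\end{lemma}

\begin{proof}
Let $z$, with $\|z\|\le2$, be a function of one configuration of the trajectory, with Lipschitz constant bounded in $N$. By (S3), $z_u=\E[z|\G_u]$ satisfies $dz_u=A_u\,dB_u$, where the operator norm of $A_u$ has bounded moments. Since $e$ is convex, It\^o's formula gives
\begin{equation}
\frac d{du}\E\,\En(z_u)\ge\frac1{2N}\E\tr(S_uA_uA_u^{\sf T}),\qquad S_u=\nabla^2U(z_u)+2\sqrt{\xi''(\|z_u\|^2)} .
\label{eq:ito}
\end{equation}
By Lemma~\ref{lem:wick} the negative part of $S_u$ has trace $o(N)$. So the right side is at least $-o_N(1)$, which proves monotonicity.

Next we show that $a_t=\E X_t$ has norm $o_N(1)$. Its disorder average, denoted by a bar, vanishes by rotational invariance. The covariance of $\nabla U(x)$ and $\nabla U(y)$ is $\xi'(\langle x,y\rangle)$ times the identity, plus a bounded matrix of rank one. Apply the Gaussian Poincar\'e inequality in the couplings, and use (S3). With two independent runs $X$ and $X'$,
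\[
\overline{\|a_t\|^2}\le K(t)\int_0^t\!\!\int_0^t\overline{\E|\xi'(\langle X_u,X'_v\rangle)|}\,du\,dv+o_N(1).
\]
Here $\langle X_u,X'_v\rangle=\langle a_u,a_v\rangle+o_N(1)$ and $|\xi'(r)|\le K|r|$. Gronwall's inequality gives $\overline{\|a_t\|^2}=o_N(1)$. The convergence is almost sure, because $\|a_t\|$ is $K(t)/\sqrt N$-Lipschitz in the couplings where the derivative bounds hold. Hence $\En(m_{-1})=o_N(1)$.

Finally take $z=m_u-\eta V_u$ with $\eta$ small. Monotonicity, homogeneity and Taylor's formula give
\[
-K\eta^p\,\E\|V_u\|^2-o_N(1)\le\E\,\En(z)\le\E\,\En(m_u)-(\eta-K\eta^2)\,\E\|V_u\|^2 .
\]
Fixing $\eta$ small enough proves the last claim.
\end{proof}

\begin{proposition}\label{prop:th}
There is a function $\epsilon(L)$, tending to zero as $L\to\infty$, such that
\begin{equation}
\limsup_N\ \sup_x\F(P_L(x,\cdot))\le\fth+\epsilon(L).
\label{eq:upper}
\end{equation}
If $t\to\infty$ and $L\to\infty$ sufficiently slowly, then $r_{t-L}\to q$ and $\E\,\En(m_{t-L})\to0$. The hypothesis of Lemma~\ref{lem:tap}(b) holds.
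\end{proposition}

\begin{proof}
By Eq.~(\ref{eq:budget}), for any $x$ there is $u\in[1,L]$ with $\I(P_u(x,\cdot))\le K/L$. As $L\to\infty$ these measures are locally stationary. Lemma~\ref{lem:loc}(b), Eq.~(\ref{eq:floc}) and the decrease of $\F$ give Eq.~(\ref{eq:upper}).

The limit of $\F(\nu_t)$ as $N\to\infty$ is decreasing and bounded, so it tends to a constant $\F_\infty$ as $t\to\infty$. By (S1), $\I(\nu_t)\le K[\F(\nu_{t-1})-\F(\nu_t)]\to0$. Hence $\nu_{t-L}$ is locally stationary for fixed $L$, and $r_{t-L}\to C_{\rm st}(2L)\in[q,1)$.

By (S3) the measure $P_L(X_{t-L},\cdot)$ has $\delta=o_N(1)$ about its mean $m_{t-L}$. Lemma~\ref{lem:tap}(a) gives
\begin{equation}
\fth+\epsilon(L)\ge\Phi(t-L,t)-o(1)\ge\E\,\En(m_{t-L})+f_*(r_{t-L})-o(1).
\end{equation}
The first term on the right is asymptotically nonnegative by Lemma~\ref{lem:mart}. The function $f_*$ is strictly increasing, and $f_*(q)=\fth$. Letting $L\to\infty$ forces both stated limits. The measures $P_L(X_{t-L},\cdot)$ then provide the family required in Lemma~\ref{lem:tap}(b).
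\end{proof}

\subsection{The free energy on the aging time scale}

We first show that a single thermal sample determines the center of a threshold state.

\begin{lemma}\label{lem:id}
Let $z$ be random, with $\|z\|^2=q$, $\En(z)\to0$ and $\|N\nabla\En(z)\|\to0$. Given $z$, let $Y$ have a law $\nu$ with $\delta(\nu,z)\to0$ and $\F(\nu)\le\fth+o(1)$. Then there is a function $\hat z$ such that $\|\hat z(Y)-z\|\to0$.
\end{lemma}

\begin{proof}
We claim that every measure $\nu'$ satisfies
\begin{equation}
\F(\nu')\ge\fth-K\,\mathcal W(\nu,\nu')^2-o(1).
\label{eq:localmin}
\end{equation}
Fix $\epsilon>0$. We cut the sphere into at most $M(\epsilon)$ cells, with $\nu'$-weights $\alpha_a$, conditional laws $\nu'_a$ and means $y_a$, such that $\sum_a\alpha_a\delta(\nu'_a,y_a)\le\epsilon$. The construction is that of the weak regularity lemma~\cite{FK}. Let $N\ell_a$ be the top eigenvalue of the covariance of $\nu'_a$, so that $\delta(\nu'_a,y_a)^2\le\ell_a$. If $\sum\alpha_a\ell_a>\epsilon^2$, slice every cell into slabs of width $\epsilon$ orthogonal to its top eigenvector. This raises $\sum\alpha_a\|y_a\|^2\le1$ by at least $3\epsilon^2/4$, so the process stops after at most $2/\epsilon^2$ rounds.

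Since $f_*'(q)=0$, the point $z$ is asymptotically critical for $f$, and $f(z)\to\fth$. For a cell with small $\delta$ we thus have $\F(\nu'_a)\ge\fth-K\|y_a-z\|^2$, up to an error that vanishes with $\delta$. For $y_a$ near $z$ this follows from Lemma~\ref{lem:tap}(a) and Taylor's formula. Otherwise it follows from $\F\ge-K$. Also $\F(\nu')\ge\sum\alpha_a\F(\nu'_a)-N^{-1}\log M$.

Couple $\nu$ and $\nu'$ optimally. If $y^0_a$ is the mean of the $\nu$-sample given that its partner lies in cell $a$, then $\alpha_a\|y^0_a-z\|^2\le\delta(\nu,z)$. Hence
\[
\sum_a\alpha_a\|y_a-z\|^2\le2\mathcal W(\nu,\nu')^2+2M\delta(\nu,z).
\]
Taking the limit, and then $\epsilon\to0$, proves Eq.~(\ref{eq:localmin}).

Apply this to $\nu'=\nu P_\tau$. By (S2) the loss $\Sigma=\F(\nu)-\F(\nu P_\tau)$ satisfies $\Sigma\le K\tau\Sigma+o(1)$, so $\Sigma\to0$ for $\tau=1/2K$. By (S1) the dissipation tends to zero at all later fixed times. Thus $\F(\nu P_u)\to\fth$ and the mean of $\nu P_u$ stays at $z$, uniformly for $u\le L$, if $L\to\infty$ slowly.

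By Eq.~(\ref{eq:budget}) we can choose a deterministic $u\in[1,L]$ with $\E\,\I(P_u(Y,\cdot))\to0$. Lemma~\ref{lem:loc}(b) gives $\F(P_u(Y,\cdot))\le f_{\rm loc}(\mu_Y)+o(1)$, where $\mu_Y$ is the multiplier of this measure. By convexity, the mean of the left side is at least $\fth-o(1)$. So $\mu_Y\to\mu_{\rm th}$ by Eq.~(\ref{eq:floc}), and Lemma~\ref{lem:loc}(b) gives $\|\bar X_u(Y)\|^2\le q+o(1)$. The mean of $\bar X_u(Y)$ given $z$ is $z+o(1)$, whose squared norm is already $q$. Its variance therefore vanishes, and $\hat z=\bar X_u$ has the required property.
\end{proof}

\begin{proposition}\label{prop:main}
Fix $c>0$. If $s\to\infty$, $t-s\to\infty$ and $C(t,s)\ge c$, then $\Phi(s,t)\to\fth$.
\end{proposition}

\begin{proof}
The upper bound is Eq.~(\ref{eq:upper}). For the lower bound we join the past to $X_t$ by a chain of nearby threshold states.

Take $L\le t-s$ as in Proposition~\ref{prop:th}. Since $\E\langle X_t,X_s\rangle=\E\langle m_s,X_s\rangle$, we have $r_s\ge c^2-o_N(1)$. Fix an integer $\ell$ and choose times $s=u_0\le\dots\le u_\ell=t-L$ with $r_{u_j}=\theta^2r_{u_{j+1}}$. Then $0\le1-\theta\le K/\ell$. Put
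\[
z_j=\sqrt q\;m_{u_j}/\|m_{u_j}\| .
\]
Lemma~\ref{lem:mart}, Proposition~\ref{prop:th} and self-averaging show that $\En(m_{u_j})\to0$ and $\|V_{u_j}\|\to0$. By homogeneity each $z_j$ satisfies the hypotheses on $z$ in Lemma~\ref{lem:id}.

Set $Y_\ell=X_t$. For $j<\ell$ draw $Y_j$ from the measure $\nu_{z_j}$ of Lemma~\ref{lem:tap}(b), with $\epsilon\to0$ slowly. These draws are independent given the trajectory. For every $j\le\ell$, the law of $Y_j$ given $\G_{u_j}$ has $\delta\to0$ about $z_j$, and its free energy tends to $\fth$.

The chain rule, written in the two possible orders, is
\begin{equation}
F(Y_{j+1}|\G_s)+F(Y_j|Y_{j+1},\G_s)=F(Y_j|\G_s)+F(Y_{j+1}|Y_j,\G_s).
\label{eq:chain}
\end{equation}
Conditioning on the whole trajectory gives $F(Y_j|Y_{j+1},\G_s)\le\fth+o(1)$.

To bound the last term, condition first on $\G_{u_j}$. Up to $o(1)$, $z_{j+1}$ is a deterministic multiple of $m_{u_{j+1}}$. This multiple has conditional mean $\theta z_j+o(1)$, and its covariance has operator norm bounded in $N$. So the law of $Y_{j+1}$ given $\G_{u_j}$ has $\delta\to0$ about $\theta z_j$.

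Now $Y_j$ and $Y_{j+1}$ are independent given $\G_{u_j}$. Hence the law of $Y_{j+1}$ given $Y_j$ is a mixture of these laws. By Lemma~\ref{lem:id} their centers all agree with $\theta\hat z(Y_j)$ in the limit. By convexity the mixture has $\delta\to0$ about this point. Lemma~\ref{lem:tap}(a) and $\En(\theta z_j)=\theta^p\En(z_j)\to0$ give
\begin{equation}
F(Y_{j+1}|Y_j,\G_s)\ge F(Y_{j+1}|Y_j)\ge f_*(\theta^2q)-o(1).
\end{equation}

By Eq.~(\ref{eq:fstar}), $f_*'$ has a double zero at $q$, so $\fth-f_*(\theta^2q)\le K/\ell^3$. Sum Eq.~(\ref{eq:chain}) over $j$ and use $F(Y_0|\G_s)\to\fth$. The result is
\begin{equation}
\Phi(s,t)=F(Y_\ell|\G_s)\ge\fth-K/\ell^2-o(1),
\end{equation}
and $\ell$ is arbitrary.
\end{proof}

\section{Time reparametrization symmetry}
\label{sec:TRS}

We now compute the cost of changing the clock. The following lemma holds for any smooth potential, and hence for interactions of any range. The drift in its proof is the one used for thermodynamic uncertainty relations~\cite{DS}. The case $u\le u'$ is the classical version of an inequality of Alhambra and Woods~\cite{AW}.

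\begin{lemma}\label{lem:clock}
For any initial law $\nu$ and any $u,u'\ge2L>0$,
\[
\frac1ND(\nu P_u\|\nu P_{u'})\le\max\Big(1,\frac u{u'}\Big)\big[\F(\nu P_L)-\F(\nu P_{\max(u,u')})\big].
\]
\end{lemma}

\begin{proof}
Let $\varrho_a$ be the density of $\nu P_a$ with respect to $\pi$. Take a piecewise linear clock $a(v)$, $0\le v\le u'$, with $a(v)=v$ for $v\le L$, $a\ge L$ afterwards, and $a(u')=u$. Add to the Langevin equation the drift $(1-\dot a)\nabla\log\varrho_{a(v)}$. The new Fokker--Planck equation is solved by $\varrho_{a(v)}$, so the final law is $\nu P_u$. By Girsanov's theorem,
\[
\frac1ND(\nu P_u\|\nu P_{u'})\le\frac14\int_L^{u'}(1-\dot a)^2\,\I(\nu P_{a(v)})\,dv .
\]
If $u\le u'$, use slope $1$ until $(u+u')/2$ and slope $-1$ afterwards. The cost is the loss of free energy between $u$ and $(u+u')/2$. If $u>u'$, use the constant slope $\lambda=(u-L)/(u'-L)\le2u/u'$. The cost is $(\lambda-1)^2/4\lambda\le u/u'$ times the loss between $L$ and $u$.
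\end{proof}

\begin{theorem}\label{thm}
Let $p\ge3$ and $0<T\le T_d$. Fix $k\ge2$, $c>0$ and $\Lambda\ge1$. Let $t_1<\dots<t_k$ and $s_1,\dots,s_k$ be positive times depending on $b$, the latter in any order, and put $t_0=s_0=0$. Assume that:
\begin{itemize}
\item[(i)] any two of $t_0,\dots,t_k$, and any two of $s_0,\dots,s_k$, are at least $b$ apart;
\item[(ii)] $|s_j-s_{j-1}|\le\Lambda(t_j-t_{j-1})$ for $1\le j\le k$;
\item[(iii)] there is an interval $[w,w']$, with $w\ge b$ and $C(w',w)\ge c$, that contains $s_1,\dots,s_k$ and the times $\min(s_{j-1},s_j)+t_j-t_{j-1}$ for $j\ge2$.
\end{itemize}
Then
\begin{equation}
\lim_{b\to\infty}\ \limsup_{N\to\infty}\ \frac1ND(\PP_\bs\|\PP_\bt)=0 .
\end{equation}
\end{theorem}

Condition (iii) says that the system does not decorrelate completely. It holds whenever all the times lie in the first half of an interval across which the correlation is at least $c$. For example, under simple aging the theorem applies to $t_j=b\tau_j$ and $s_j=b\,s(\tau_j)$, for fixed $0<\tau_1<\dots<\tau_k$ and any positive injective function $s$. The theorem itself assumes no scaling form.

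\begin{proof}
Suppose that $w\le a$ and $a+b/2\le a'\le w'$. Then $\Phi(a,a')\ge\Phi(w,w')$ by monotonicity. Proposition~\ref{prop:main} and Eq.~(\ref{eq:upper}) give, uniformly,
\begin{equation}
\Phi(a,a')\to\fth .
\label{eq:window}
\end{equation}

We evaluate the action (\ref{eq:action}) on the reparametrized trajectory, one link at a time. For $j\ge2$ let $a<a'$ be the times $s_{j-1},s_j$ in increasing order. Put $u=a'-a$ and $u'=t_j-t_{j-1}$. The kernel is symmetric, so whatever the order of $s_{j-1}$ and $s_j$,
\[
\frac1N\E\log p_{u'}(X_{s_{j-1}},X_{s_j})=\Phi(a,a')-\frac1N\E\,D\big(P_u(X_a,\cdot)\,\|\,P_{u'}(X_a,\cdot)\big).
\]
By Lemma~\ref{lem:clock} with $L=b/2$, the relative entropy term is at most
\[
\Lambda\big[\Phi(a,a+b/2)-\Phi(a,a+\max(u,u'))\big].
\]
This tends to zero by (iii) and Eq.~(\ref{eq:window}). So each link contributes $\fth+o(1)$.

The first factor contributes $\F(\nu_{s_1})-N^{-1}D(\nu_{s_1}\|\nu_{t_1})$. This tends to $\F_\infty$, by Lemma~\ref{lem:clock} with $\nu=\omega$. Therefore, writing $\E_\bs$ for the average under $\PP_\bs$,
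\begin{equation}
-\E_\bs\,\Sa_\bt\to\F_\infty+(k-1)\fth .
\label{eq:fp}
\end{equation}
To compute $-\E_\bs\Sa_\bs$, sort the $s_j$ and use the Markov property. We obtain the free energy at the earliest time plus $k-1$ values of $\Phi$. By Eq.~(\ref{eq:window}) the limit is the same as in Eq.~(\ref{eq:fp}). The difference $\E_\bs(\Sa_\bt-\Sa_\bs)$ is $N^{-1}D(\PP_\bs\|\PP_\bt)$.
\end{proof}

The theorem has three immediate consequences. First, the negative part of $\log(d\PP_\bs/d\PP_\bt)$ has $\PP_\bs$-mean at most $1/e$. Hence the effective actions themselves agree:
\begin{equation}
\E_\bs\,|\Sa_\bt-\Sa_\bs|\to0 .
\end{equation}
Second, weight the trajectories by $d\PP_\bs/d\PP_\bt$. By Girsanov's theorem this adds a force $\mathsf f$ with $\int_0^{t_k}\E\|\mathsf f\|^2dt=4D(\PP_\bs\|\PP_\bt)/N\to0$. The forced system has at the times $t_j$ exactly the joint law that the free system has at the times $s_j$. Third, the entropy inequality shows that any event with $\PP_\bs$-probability at least $1/2$ has $\PP_\bt$-probability $e^{-o(1)N}$. Likewise, for any bounded function $\Theta$ of the $k$ configurations,
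\begin{equation}
\frac1N\log\E_\bt\,e^{N\Theta}\ge\E_\bs\,\Theta-o(1).
\label{eq:gf}
\end{equation}

The fast dynamics is not symmetric. Take $\bs=(w,w+u)$ and $\bt=(w,w+u')$ with fixed $u\ne u'$ and $w\to\infty$. By (S1), $P_{u'}(x,\cdot)$ satisfies a logarithmic Sobolev inequality with a constant $K(u')$~\cite{BGL}, so the overlap with $x$ has Gaussian concentration. The entropy inequality gives
\begin{equation}
\frac1ND(\PP_\bs\|\PP_\bt)\ge\frac{[C_{\rm st}(u)-C_{\rm st}(u')]^2}{K(u')}-o(1),
\end{equation}
and the limit is positive by Lemma~\ref{lem:loc}(a). So the gaps in (i) must diverge.

It remains to check that the symmetry acts nontrivially, that is, that the correlation leaves its plateau.

\begin{proposition}\label{prop:web}
For fixed $s$, $C(t,s)\to0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Let $A_u$ and $A'_u$ be the martingale coefficients of $X_t$ and $X_s$. Then
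\[
\E\langle X_t,X_s\rangle=\frac1N\int_{-1}^s\E\tr(A_u^{\sf T}A'_u)\,du+o_N(1),
\]
and both $A$ and $A'$ have norm at most one in this inner product. Fix $r_0,\eta>0$. The times with $r_u\le r_0$ contribute at most $\sqrt{r_0}$. At the other times, split the trace using the spectral projection at level $\eta$ of the matrix $S_u$ in Eq.~(\ref{eq:ito}), with $z=X_t$.

The part above $\eta$ contributes at most $[2\E\,\En(m_s)/\eta+o_N(1)]^{1/2}$. This vanishes as $t\to\infty$, by Lemma~\ref{lem:mart} and Proposition~\ref{prop:th}. By Lemma~\ref{lem:wick} the part below $\eta$ has rank at most $K(r_0)\eta^{3/2}N$. The moments of the operator norm of $A'_u$ do not depend on $t$, so this part contributes at most $K(s,r_0)\eta^{3/4}$. Let $t\to\infty$, then $\eta\to0$, then $r_0\to0$.
\end{proof}

Fix $c\in(0,q)$. By Proposition~\ref{prop:web}, for each large $w$ there is a $w'$ with $C(w',w)=c$. Before that time the correlation passes through every $c'\in(c,q)$, at a time $w''$ with $w''-w\to\infty$ by Lemma~\ref{lem:loc}(a). Apply the theorem to $\bt=(w,w')$ and $\bs=(w,w'')$. It shows that the overlap $\langle X_w,X_{w'}\rangle$, whose typical value is $c$, lies near any $c'\in(c,q)$ with probability $e^{-o(1)N}$. By Eq.~(\ref{eq:gf}) and Jensen's inequality,
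\begin{equation}
\liminf\frac1N\log\E\,e^{\lambda X_w\cdot X_{w'}}\ge\max(\lambda c,\lambda q).
\end{equation}
The left side vanishes at $\lambda=0$, so it has a corner at zero source. This is the usual signature of spontaneous symmetry breaking.

A non-monotonic example is $\bs=(w,w',w+b)$ with $\bt=(w,w',2w'-w-b)$, where $b$ diverges slowly enough that $C(w+b,w)\to q$. It shows that the glass can decorrelate to overlap $c$ and then return to its earlier state, at a cost that vanishes per spin.

\section{Discussion and conclusion}
\label{sec:conc}

We have found a symmetric and a non-symmetric regime in the same quench. At fixed time differences, a change of clock has an extensive cost. At diverging time differences within an aging window, the cost is subextensive. The reason is Eq.~(\ref{eq:fp}): each link of the effective action contributes the same constant $\fth$, whatever its duration and direction. For the infinite range model this gives a precise meaning, and a proof, to the irrelevance of the time derivative that was obtained by power counting in~\cite{MC}. It also extends the symmetry to rearrangements that do not preserve the order of the times. The reparametrized trajectories form a family of vanishing cost, as Goldstone modes should.

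The result has limits. The invariance is in relative entropy per spin, and so it concerns typical trajectories and their reparametrized images. We have not shown that $N^{-1}\log Z_\bt[l]$ is invariant at sources of order one per spin, which select atypical trajectories, and we have not included response sources. The clock may be slowed by an unbounded factor, but it may be accelerated only by a fixed, arbitrarily large one. We obtain no rate of convergence.

The proof of Theorem~\ref{thm} uses the form of the couplings only through the convergence of $\F(\nu_t)$ and Eq.~(\ref{eq:window}). For any other reversible Langevin dynamics, including p-spin models of other ranges, the same symmetry therefore holds in every window where the conditional free energy is asymptotically constant. Mixed spherical models are a natural next case. There the energy reached by the dynamics need not saturate the bound of Lemma~\ref{lem:mart}, and a different chain of states would be needed.

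\end{document}
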